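\documentclass[twoside,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{Notation}[thm]{Notation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\title[Factorial varieties of doubly exponential regularity]{Factorial varieties can have doubly exponential regularity}
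\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bayer and Mumford conjectured that a reduced equidimensional ideal generated in degree at most $d$ in $n$ variables has regularity at most $d^{O(n)}$. We show that this fails even for projectively normal varieties of codimension two and, in characteristic zero, for varieties of codimension three with factorial coordinate ring. In both classes the regularity can be as large as $d^{2^{\Omega(n)}}$, and this persists if one also imposes any fixed Serre condition $(S_s)$. The examples come from line bundles on powers of an elliptic curve and from Sylvester's sequence.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a homogeneous ideal of $R=k[x_1,\ldots,x_n]$, generated in degree at most $d$. The Castelnuovo--Mumford regularity $\reg(I)$ governs the degrees of the syzygies of $I$, and so the cost of computing with it. One always has $\reg(I)\le (2d)^{2^{n-2}}$ (see \cite{CS}), and the ideals of Mayr and Meyer show that a double exponential cannot be avoided \cite{MM, BS}. Those ideals are far from reduced, and the ideals of varieties have been expected to behave much better.

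\begin{conj}[{Bayer--Mumford \cite[\S 3]{BM}}]\label{BMconj}
If $I$ is reduced and equidimensional, then $\reg(I)\le d^{O(n)}$.
\end{conj}

We recall what is known for the prime ideal $P$ of a projective variety $X$ of codimension $c$.
\begin{itemize}
\item If $X$ is smooth and ${\rm char}(k)=0$, then $\reg(P)\le c(d-1)+1$, by a theorem of Bertram, Ein and Lazarsfeld \cite{BEL}.
\item The same bound was extended to local complete intersections with rational singularities by Chardin and Ulrich \cite{CU}, and to those with log canonical singularities by de Fernex and Ein \cite{dFE}.
\item McCullough and Peeva \cite{MP} showed that no polynomial in the multiplicity of $R/P$ bounds $\reg(P)$. Their construction turns syzygies of large degree into generators of $P$, so $d$ is itself very large. Moreover, the Rees-like algebras on which it rests are never normal \cite{MMM}.
\end{itemize}
We are not aware of a published counterexample to Conjecture~\ref{BMconj}. In view of the positive results, one might hope that it holds at least for normal varieties, or for factorial ones. We prove that neither hypothesis removes the double exponential.

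\begin{mainthm}
Let $k$ be an algebraically closed field and let $m\ge 2$. There is an $\varepsilon>0$ such that the following hold for every sufficiently large $d$.
\begin{itemize}
\item[(a)] The polynomial ring $R$ in $4m$ variables contains a homogeneous prime $P$ of height two, generated in degree at most $d$, such that $R/P$ is normal and
\[\reg(P)\ge \varepsilon\, d^{\,2^{m-1}/3}.\]
\item[(b)] If ${\rm char}(k)=0$, the polynomial ring $R$ in $6m$ variables contains a homogeneous prime $P$ of height three, generated in degree at most $d$, such that $R/P$ is a unique factorization domain and
\[\reg(P)\ge \varepsilon\, d^{\,2^{m-1}/5}.\]
\end{itemize}
\end{mainthm}

Both heights are the least possible: a prime of height one is principal, and a prime of height two with factorial quotient is a complete intersection by the work of Evans and Griffith \cite{EG2}. In (a) the large degrees occur already among the first syzygies of $P$. At the cost of a constant factor in the number of variables, one can also require $(S_s)$ for any fixed $s$, together with $(R_3)$ in (a) and $(R_6)$ in (b); see Table~\ref{table}. Our method does not give $(R_\ell)$ for larger $\ell$.

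The proof has two steps. First we construct a module whose syzygies have small degree for a prescribed number of steps and then jump. It is a cohomology module of line bundles on a power of an elliptic curve, and it is nonzero in multidegree $(a_1,\ldots,a_m)$ exactly when $\sum 1/a_i>1/D$. The greedy expansion of $1/D$ into unit fractions locates a corner of this region at doubly exponential distance. Abelian varieties were used to produce unexpected behavior of regularity in \cite{CEL}, and Sylvester's sequence is a known source of extremal examples (e.g.\ \cite{ETW}). We separate the cohomological degrees by the K\"unneth formula and a finite projection, a device that Eisenbud and Schreyer used to construct supernatural bundles \cite{ES}.

In the second step we turn a syzygy of this module into a prime ideal. Ullery \cite{Ul} also builds ideals of large regularity from modules, but obtains nonreduced schemes. In height two we use a Bourbaki sequence, following \cite{BEG, EG1}. In height three we use the Pfaffian complex of Buchsbaum and Eisenbud \cite{BE}, which was globalized to vector bundles in \cite{Ok, Wa}.

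Section 2 fixes notation and proves a specialization result that serves both cases. The module is constructed in Section 3. Sections 4 and 5 treat heights two and three, respectively.

\section{Notation and general results}

\begin{Notation}\label{not}
The field $k$ is algebraically closed, and $R$ is a standard graded polynomial ring over $k$ in $n$ variables. For a finitely generated graded $R$-module $M$:
\begin{itemize}
\item $t_i(M)$ is the largest degree in which $\Tor_i^R(M,k)$ is nonzero, and $\reg(M)=\max_i\{t_i(M)-i\}$;
\item $M^*=\Hom_R(M,R)$;
\item $M_{\ge e}$ is the submodule of elements of degree at least $e$.
\end{itemize}
A ring $B$ satisfies $(S_s)$ if $\depth B_\p\ge\min\{s,\h\p\}$ for all primes $\p$, and $(R_\ell)$ if its singular locus has codimension greater than $\ell$.
\end{Notation}

Our examples depend on integers $m$, $g$ and $s$. They have $n=m(g+1)$ variables and regularity at least $\varepsilon d^{\,2^{m-1}/g}$. Table~\ref{table} lists the value of $g$ needed for each set of properties; here $s\ge2$, and the last two rows require characteristic zero.

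\begin{table}[ht]
\begin{tabular}{|l|c|c|l|}
\hline
Properties & $\h(P)$ & $g$ & Reference\\
\hline\hline
$R/P$ normal & 2 & $3$ & Thm~\ref{ht2}\\
$R/P$ normal, $P$ linear for $p$ syzygy steps & 2 & $p+3$ & Thm~\ref{ht2}\\
$R/P$ satisfies $(R_3)$ and $(S_s)$ & 2 & $\max\{5,s+1\}$ & Thm~\ref{ht2}\\
\hline
$R/P$ factorial & 3 & $5$ & Thm~\ref{ht3}\\
$R/P$ factorial, with $(R_6)$ and $(S_s)$ & 3 & $\max\{9,2s+1\}$ & Thm~\ref{ht3}\\
\hline
\end{tabular}
\medskip
\caption{Prime ideals of doubly exponential regularity}\label{table}
\end{table}

We will use the following known results.

\begin{thm}[{\cite[\S 6 and \S 16]{Mu}}]\label{abelian}
Let $L$ be a line bundle on an abelian variety of dimension $m$.
\begin{itemize}
\item[(a)] One has $\chi(L)=(L^m)/m!$.
\item[(b)] If $L$ is ample, then $H^q(L)=0$ for $q>0$.
\item[(c)] If $H^0(L)\ne0$, then $\chi(L)\ge0$; if moreover $\chi(L)>0$, then $L$ is ample.
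\end{itemize}
\end{thm}

\begin{lem}[Acyclicity Lemma \cite{PS}]\label{acyclic}
Let $0\to C_c\to\cdots\to C_0$ be a complex of finitely generated modules over a Noetherian local ring. If $\depth C_i\ge i$ and $H_i(C)$ has finite length for all $i>0$, then $H_i(C)=0$ for all $i>0$.
\end{lem}

\begin{thm}[{Ravindra--Srinivas \cite[Theorem 1]{RS}}]\label{lefschetz}
Assume ${\rm char}(k)=0$. Let $X$ be an irreducible projective variety of dimension at least $4$ that is regular in codimension one, and let $X'$ be a general hyperplane section. Then the restriction map $\Cl(X)\to\Cl(X')$ of divisor class groups is an isomorphism.
\end{thm}

Recall also that a normal standard graded domain $B$ of dimension at least two is factorial if and only if $\Cl(\Proj B)$ is generated by the hyperplane class.

Our primes will first be constructed with generic coefficients, over a ring with many additional variables. The next proposition removes those variables.

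\begin{prop}\label{special}
Let $Z\subseteq\Spec R$ be the closed set of a homogeneous proper ideal of height $h$, and let $U$ be its complement. Let $s\ge2$, and let $G_0=R,G_1,\ldots,G_c$ be finitely generated graded torsion-free $R$-modules that are locally free on $U$ and satisfy
\[\depth (G_i)_\p\ge s+i\qquad\text{for all }\p\in Z\text{ and }0\le i\le c.\]
Let $T=R[y_1,\ldots,y_q]$ be standard graded, let
\[\mathbb G:\quad 0\to G_c\otimes_RT\to\cdots\to G_1\otimes_RT\to T\]
be a sequence of $T$-linear maps of degree zero, and let $Q$ be the image of the last one. Let $Y$ be an integral affine variety of dimension $q-c$ whose singular locus has codimension at least $\kappa$. Assume that $U$ is covered by affine open sets $U'$ over which $\mathbb G$ is an acyclic complex and $\Spec(T/Q)$ is isomorphic to $U'\times Y$, and that $\kappa'=\min\{\kappa,h-c\}\ge2$.
\begin{itemize}
\item[(a)] There are a homogeneous prime $P\subseteq R$ of height $c$ and an exact sequence of graded modules
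\[0\to G_c\to\cdots\to G_1\to P\to0\]
such that $R/P$ is normal and satisfies $(S_s)$ and $(R_{\kappa'-1})$.
\item[(b)] Let $K$ be the fraction field of $R$. If ${\rm char}(k)=0$, $n-c\ge4$, and $K\otimes_kk[Y]$ is factorial, then $P$ can be chosen so that $R/P$ is factorial.
\end{itemize}
\end{prop}

\begin{proof}
(a) Set $B=T/Q$. The terms of $\mathbb G$ are torsion-free and $\mathbb G$ is a complex over $U$, so it is a complex. If a prime $\q$ of $T$ lies over $Z$, then $\depth(G_i\otimes T)_\q\ge s+i$ by flatness. Applying Lemma~\ref{acyclic} at a minimal prime of the support of $\bigoplus_{i>0}H_i(\mathbb G)$, we see that $\mathbb G$ is acyclic. The Depth Lemma then gives $\depth B_\q\ge s$ for all primes $\q$ of $B$ over $Z$. Over $U$, the ideal $Q$ has height $c$ and $B$ has a locally free resolution of length $c$, so $B$ is Cohen--Macaulay there. Hence $B$ satisfies $(S_s)$ and its associated primes lie over $U$.

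The part of $\Spec B$ over $U$ is covered by the integral open sets $U'\times Y$, any two of which meet. Therefore $B$ is a domain of dimension $n+q-c$. A prime of $B$ over $Z$ has height at least $h-c$, so $B$ satisfies $(R_{\kappa'-1})$. In particular $B$ is normal.

At the homogeneous maximal ideal we have $\depth(G_i\otimes T)\ge q+s+i$, and hence $\depth B\ge q+s$. Choose successively general linear forms $\ell_1,\ldots,\ell_q\in T$. They form a regular sequence on $B$, and $T=R[\ell_1,\ldots,\ell_q]$, so they also form a regular sequence on each $G_i\otimes T$. Thus $\mathbb G$ remains acyclic modulo $(\ell_1,\ldots,\ell_q)$. This gives the required exact sequence, where $R/P=B/(\ell_1,\ldots,\ell_q)$ has dimension $n-c$.

As before, $R/P$ has depth at least $s$ at its primes in $Z$, and is Cohen--Macaulay of codimension $c$ at its primes in $U$. So it is equidimensional and satisfies $(S_s)$. By Bertini's theorem the singular locus of $\Proj(R/P)$ has codimension at least $\kappa'$, and the vertex of the cone has codimension $n-c\ge h-c$. Hence $R/P$ satisfies $(R_{\kappa'-1})$ and is normal. Since $(R/P)_0=k$, it is a domain.

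(b) Let $\pi$ be a prime element of $R$. We claim that $\pi$ is prime in $B$. Since $B$ is normal, the associated primes of $B/\pi B$ have height one, so they lie over $U$. Since $h\ge2$, the hypersurface $V(\pi)$ meets $U$. Over $U$ the scheme $\Spec(B/\pi B)$ is covered by the sets $(V(\pi)\cap U')\times Y$, so it is integral there. This proves the claim.

Now $B\otimes_RK\cong K\otimes_kk[Y]$ is factorial, and it is obtained from $B$ by inverting prime elements. By Nagata's criterion $B$ is factorial, so $\Cl(\Proj B)$ is generated by the hyperplane class. Each of the $q$ hyperplane sections in (a) is taken on a variety of dimension at least $n-c\ge4$. By Theorem~\ref{lefschetz}, the hyperplane class also generates $\Cl(\Proj(R/P))$. As $R/P$ is normal, it is factorial.
\end{proof}

\section{A module with a late jump in its syzygies}

The following notation is in force for the rest of the paper.

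\begin{Notation}\label{not2}
Fix $m\ge2$ and $g\ge1$, set $n=m(g+1)$, and let $D\ge2n$ be an integer.
\begin{itemize}
\item $R={\rm Sym}(V_1\oplus\cdots\oplus V_m)$, where $\dim V_i=g+1$. Besides its standard grading, $R$ has the $\ZZ^m$-grading in which $V_i$ has degree the $i$th unit vector $\mathbf e_i$.
\item $Z\subseteq\Spec R$ is the union of the $m$ linear spaces defined by the ideals $V_iR$. It has codimension $g+1$, and $U$ is its complement.
\item For $a\in\ZZ_{\ge1}^m$ we write $|a|=\sum a_i$ and
\[\Delta(a)=\frac1D-\sum_{i=1}^m\frac1{a_i}.\]
\item Constants implied by $O(\cdot)$ depend only on $m$ and $g$.
\end{itemize}
\end{Notation}

This section is devoted to the following statement.

\begin{prop}\label{module}
There is a finitely generated graded $R$-module $W$, supported on $Z$, whose minimal free resolution $F_\bullet$ satisfies:
\begin{itemize}
\item[(a)] $F_i=R(-i)^{\beta_i}$ with $\beta_i=O(D^g)$, for $0\le i\le g$;
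\item[(b)] $t_{g+1}(W)-(g+1)\ge D^{2^{m-1}}$.
\end{itemize}
\end{prop}

\subsection{Line bundles on a power of an elliptic curve}

Let $E$ be an elliptic curve with origin $o$, let $H=\OO_E(2o)$, and let $\sigma:E^m\to E$ be the sum map. The equation $\Delta(a)=0$ has finitely many solutions $a\in\ZZ_{\ge1}^m$. Indeed, if $m$ unit fractions have a given sum, then the smallest denominator is bounded, and one concludes by induction on $m$. We can therefore choose a torsion element $\alpha\in\Pic^0(E)$ whose order exceeds $a_1\cdots a_m$ for every solution $a$. Set $\lambda=H^D\otimes\alpha$ and
\[L_a=(H^{a_1}\boxtimes\cdots\boxtimes H^{a_m})\otimes\sigma^*\lambda^{-1}\qquad\text{for }a\in\ZZ_{\ge1}^m.\]

\begin{lem}\label{cohomology}
One has $\chi(L_a)=2^mD\,a_1\cdots a_m\,\Delta(a)$. The cohomology of $L_a$ is concentrated in degree $0$ if $\Delta(a)>0$, is concentrated in degree $1$ if $\Delta(a)<0$, and vanishes if $\Delta(a)=0$.
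\end{lem}

\begin{proof}
Let $\Gamma_i$ be a fiber of the $i$th projection of $E^m$, and let $\Gamma_0$ be a fiber of $\sigma$. Each $\Gamma_i$ has square zero, and any $m$ of $\Gamma_0,\ldots,\Gamma_m$ have intersection number one. The numerical class of $L_a$ is $2(\sum_{i\ge1}a_i\Gamma_i-D\Gamma_0)$, so Theorem~\ref{abelian}(a) gives
\[\chi(L_a)=2^m\Big(\prod_ia_i-D\sum_i\prod_{j\ne i}a_j\Big),\]
which is the stated formula.

The bundle $\lambda$ is very ample, so it is represented by a reduced divisor on $E$. The preimage $\Gamma$ of this divisor under $\sigma$ is a disjoint union of copies of $E^{m-1}$. Writing $A_a=H^{a_1}\boxtimes\cdots\boxtimes H^{a_m}$, we have an exact sequence
\[0\to L_a\to A_a\to A_a|_\Gamma\to0.\]
Since $A_a$ is ample, Theorem~\ref{abelian}(b) yields $H^q(L_a)=0$ for $q\ge2$.

If $\Delta(a)>0$, then $H^0(L_a)\ne0$, so $L_a$ is ample by Theorem~\ref{abelian}(c), and $H^1(L_a)=0$. If $\Delta(a)<0$, then $H^0(L_a)=0$ by the same result.

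Suppose that $\Delta(a)=0$. As $\chi(L_a)=0$, it suffices to show that $H^0(L_a)=0$. Put $w=a_1\cdots a_m$, $v_i=w/a_i$ and $v=\sum v_i$, so that $Dv=w$. For $y\in E^m$ define
\[\gamma_y:E\to E^m,\qquad x\mapsto(v_1x+y_1,\ldots,v_mx+y_m).\]
Translation by $z\in E$ fixes the elements of $\Pic^0(E)$ and pulls $H$ back to $H\otimes\varphi(z)$, where $\varphi:E\to\Pic^0(E)$ is a homomorphism. Multiplication by an integer $u$ pulls $H$ back to $H^{u^2}$, because $H$ is symmetric, and it raises the elements of $\Pic^0(E)$ to the power $u$. Therefore
\[\gamma_y^*L_a\cong H^{\sum a_iv_i^2-Dv^2}\otimes\varphi\Big(\sum_i(a_iv_i-Dv)y_i\Big)\otimes\alpha^{-v}=\alpha^{-v}.\]
This bundle has degree zero, and it is nontrivial by the choice of $\alpha$. So every section of $L_a$ vanishes along the image of $\gamma_y$, which contains $y$. Since $y$ is arbitrary, $H^0(L_a)=0$.
\end{proof}

\subsection{The cohomology modules}

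The line bundle $H^{\boxtimes g}$ on $E^g$ is ample and globally generated, so $g+1$ general sections define a finite morphism $E^g\to\PP^g$. Its $m$th power is a finite morphism
\[\Pi:(E^m)^g\cong(E^g)^m\longrightarrow(\PP^g)^m.\]
We regard $R$ as the multihomogeneous coordinate ring of $(\PP^g)^m$, and we set $\mathcal L=\Pi_*\big((\sigma^*\lambda^{-1})^{\boxtimes g}\big)$. The projection formula gives
\[H^q\big((\PP^g)^m,\mathcal L(a)\big)=H^q\big((E^m)^g,L_a^{\boxtimes g}\big)\qquad\text{for }a\in\ZZ_{\ge1}^m.\]
By Lemma~\ref{cohomology}, the groups $H^0(L_a)$ and $H^1(L_a)$ are never both nonzero. So there are no mixed terms in the K\"unneth formula, and the displayed group vanishes unless $q=0$ or $q=g$. Consider the $\ZZ^m$-graded $R$-modules
\[M'=\bigoplus_{a\in\ZZ_{\ge1}^m}H^0(\mathcal L(a))\qquad\text{and}\qquad M=\bigoplus_{a\in\ZZ_{\ge1}^m}H^g(\mathcal L(a)).\]
For $a\in\ZZ_{\ge1}^m$ we have
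\begin{equation}\label{support}
M'_a\ne0\iff\Delta(a)>0,\qquad M_a\ne0\iff\Delta(a)<0,
\end{equation}
and $\dim M_a\le|\chi(L_a)|^g$.

\begin{lem}\label{shift}
Let $b\in\ZZ_{\ge1}^m$ have a coordinate that is at least $g+2$. Then
\[\Tor_i^R(M,k)_b\cong\Tor_{i-g-1}^R(M',k)_b\qquad\text{for all }i.\]
In particular, $M$ is finitely generated and $t_i(M)\le n$ for $0\le i\le g$.
\end{lem}

\begin{proof}
On the $j$th factor $\PP^g$, let $\mathcal K^{(j)}$ be the truncated Koszul complex that has $\bigwedge^eV_j\otimes\OO(b_j-e)$ in homological degree $e$, for $0\le e\le b_j-1$. If $b_j\ge g+2$, this is the entire Koszul complex, which is locally split exact. Hence
\[\mathcal K=(\mathcal K^{(1)}\boxtimes\cdots\boxtimes\mathcal K^{(m)})\otimes\mathcal L\]
is a bounded exact complex. Its terms are direct sums of sheaves $\mathcal L(a)$ with $a\in\ZZ_{\ge1}^m$, so they have cohomology only in degrees $0$ and $g$. The complexes $H^0(\mathcal K_\bullet)$ and $H^g(\mathcal K_\bullet)$ are exactly the degree $b$ parts of the Koszul complexes of $M'$ and $M$ on the variables of $R$.

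Thus the hypercohomology spectral sequence of $\mathcal K$ has only the two rows
\[E_2^{-i,0}=\Tor_i^R(M',k)_b\qquad\text{and}\qquad E_2^{-i,g}=\Tor_i^R(M,k)_b.\]
It converges to zero, so its differential $d_{g+1}$ gives the asserted isomorphism. For $i\le g$ it follows that $\Tor_i^R(M,k)_b=0$ unless $1\le b_j\le g+1$ for every $j$, in which case $|b|\le n$. Taking $i=0$ shows that $M$ is finitely generated.
\end{proof}

\begin{lem}\label{sylvester}
One has $t_{g+1}(M)>D^{2^{m-1}}+D$.
\end{lem}

\begin{proof}
Define $z_1=D$ and $z_{i+1}=z_i(z_i+1)$. Then $z_m\ge D^{2^{m-1}}$, and
\[\frac1{z_i}-\frac1{z_i+1}=\frac1{z_{i+1}}.\]
Let $b=(z_1+1,\ldots,z_m+1)$. Summing these identities gives $\Delta(b)=1/z_{m+1}>0$, while
\[\Delta(b-\mathbf e_i)=\frac1{z_{m+1}}-\frac1{z_{i+1}}\le0\qquad\text{for }1\le i\le m.\]
By \eqref{support}, $M'_b\ne0$ and $M'_{b-\mathbf e_i}=0$ for all $i$, so $\Tor_0^R(M',k)_b\ne0$. Since $b_1\ge g+2$, Lemma~\ref{shift} gives $\Tor_{g+1}^R(M,k)_b\ne0$. Finally, $|b|>z_m+z_1$.
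\end{proof}

\begin{proof}[Proof of Proposition~\ref{module}]
Pass to the standard grading and let $W=M_{\ge n}(n)$. By \eqref{support}, $M_a=0$ when all $a_i\ge mD$. So $(V_1\cdots V_m)^{mD}$ annihilates $M$, and $W$ is supported on $Z$.

Computing with the Koszul complex, one sees that $\Tor_i^R(M_{\ge n},k)_t$ is zero for $t<n+i$, is a subspace of $\bigwedge^iR_1\otimes M_n$ for $t=n+i$, and equals $\Tor_i^R(M,k)_t$ for $t>n+i$. By Lemma~\ref{shift}, we obtain $F_i=R(-i)^{\beta_i}$ for $i\le g$, where
\[\beta_i\le\binom ni\dim M_n\le\binom ni\sum_{|a|=n}|\chi(L_a)|^g=O(D^g).\]
This proves (a). Part (b) follows from Lemma~\ref{sylvester}, because $D\ge n+g+1$.
\end{proof}

\subsection{A syzygy module}

We record the form in which Proposition~\ref{module} will be applied.

\begin{cor}\label{syzygy}
Let $2\le s\le g-1$. There is a finitely generated graded torsion-free $R$-module $N$, generated in degree $0$ and locally free on $U$, with the following properties.
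\begin{itemize}
\item[(a)] The rank $r$ of $N$ is odd, $r\ge5$, and $r=O(D^g)$. There is a map $\det:\bigwedge^rN\to R(e)$ of degree zero that is an isomorphism on $U$, where $e=O(D^g)$.
\item[(b)] $t_i(N)\le i$ for $i<g-s$, and $t_{g-s}(N)-(g-s)\ge D^{2^{m-1}}$.
\item[(c)] $\depth N_\p\ge s+1$ for all $\p\in Z$.
\item[(d)] $\reg(N^*)\le1$, and $\depth N^*_\p\ge g+1-s$ for all $\p\in Z$.
\end{itemize}
\end{cor}

\begin{proof}
Put $F'_i=F_i(s+1)$, and let $N_0$ be the image of $F'_{s+1}\to F'_s$. Let $N$ be the direct sum of $N_0$ and at most five copies of $R$, chosen so that the rank is odd and at least $5$. Parts (b) and (c) follow from Proposition~\ref{module} and the Depth Lemma, since the primes in $Z$ have height at least $g+1$.

Over $U$, the sequence $0\to N_0\to F'_s\to\cdots\to F'_0\to0$ is exact. So $N$ is locally free on $U$ and $r\le\beta_s+5$. As $Z$ has codimension at least two, taking determinants gives
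\[\Big(\bigwedge\nolimits^rN\Big)^{**}\cong R(e),\qquad e=\sum_{i=0}^s(-1)^{s-i}(s+1-i)\beta_i.\]
This proves (a).

Since $W$ is supported in codimension at least $g+1$, we have $\Ext^i_R(W,R)=0$ for $i\le g$, and in particular for $i\le s+1$. Hence
\[0\to(F'_0)^*\to\cdots\to(F'_s)^*\to N_0^*\to0\]
is exact. This is a linear resolution of length $s$ with $(F'_s)^*=R(-1)^{\beta_s}$. So $\reg(N^*)\le1$ and $\pd(N^*)\le s$, and (d) follows from the Auslander--Buchsbaum formula.
\end{proof}

In the next two sections, $\nu_1,\ldots,\nu_\mu$ denote generators of $N$ of degree $0$.

\section{The case $\h(P)=2$}

\begin{thm}\label{ht2}
Let $s\ge2$ and $g\ge s+1$. There is a homogeneous prime $P\subseteq R$ of height two such that:
\begin{itemize}
\item[(a)] $R/P$ is normal and satisfies $(S_s)$ and $(R_\ell)$, where $\ell=\min\{3,g-2\}$;
\item[(b)] $P$ is generated by forms of a single degree $d_0=O(D^g)$, and $t_i(P)\le d_0+i$ for $i<g-s$;
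\item[(c)] $\reg(P)\ge t_{g-s}(P)-(g-s)\ge d_0+D^{2^{m-1}}$.
\end{itemize}
\end{thm}

\begin{proof}
Take $N$, $r$ and $e$ from Corollary~\ref{syzygy}. Let $T=R[y_{ij}]$, where $1\le i\le r-1$ and $1\le j\le\mu$, and set
\[\psi_i=\sum_jy_{ij}\nu_j\in N\otimes T,\qquad d_0=e+r-1.\]
Consider the sequence of maps of degree zero
\[\mathbb G:\quad0\to T(-d_0-1)^{r-1}\xrightarrow{\ (\psi_1,\ldots,\psi_{r-1})\ }(N\otimes T)(-d_0)\xrightarrow{\ \delta\ }T,\]
where $\delta(\nu)=\det(\nu\wedge\psi_1\wedge\cdots\wedge\psi_{r-1})$.

On a sufficiently small affine open set $U'\subseteq U$, the module $N$ is free and the surjection $R^\mu\to N$ has free kernel. After an $\OO(U')$-linear change of the variables $y_{ij}$, the $\psi_i$ become the columns of a generic $r\times(r-1)$ matrix, and $\delta$ is given, up to a unit, by its signed maximal minors. So over $U'$ the sequence $\mathbb G$ is the generic Hilbert--Burch complex, which is acyclic. The image of $\delta$ defines $U'\times Y$, where $Y$ is the product of an affine space and the variety of $r\times(r-1)$ matrices of rank at most $r-2$. The latter is integral of codimension $2$. It is smooth away from the matrices of rank at most $r-3$, which have codimension $4$ in it.

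For $\p\in Z$ we have $\depth N_\p\ge s+1$ and $\depth R_\p\ge g+1\ge s+2$. Thus Proposition~\ref{special}(a) applies with $c=2$, $h=g+1$ and $\kappa=4$. It gives a prime $P$ satisfying (a), and an exact sequence
\[0\to R(-1)^{r-1}\to N\to P(d_0)\to0.\]
Part (b) now follows from Corollary~\ref{syzygy}(a) and (b). For $i\ge1$ the map $\Tor_i^R(N,k)\to\Tor_i^R(P(d_0),k)$ is injective. Taking $i=g-s$ proves (c).
\end{proof}

\begin{proof}[Proof of part (a) of the Main Theorem]
Apply Theorem~\ref{ht2} with $s=2$ and $g=3$, so that $n=4m$. Choose $C$, depending only on $m$, with $d_0\le CD^g$ for all $D\ge2n$. Given a large $d$, let $D$ be the greatest integer with $CD^g\le d$. Then $D\ge2n$ and $D\ge\frac12(d/C)^{1/g}$. Hence $P$ is generated in degree at most $d$, and
\[\reg(P)\ge D^{2^{m-1}}\ge\varepsilon\,d^{\,2^{m-1}/g}\]
for some $\varepsilon>0$ depending only on $m$.
\end{proof}

When $g=s+1$ the jump occurs in the first syzygies of $P$, so no choice of coordinates or of monomial order can avoid it.

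\begin{cor}
If $g=s+1$ in Theorem~\ref{ht2}, then every Gr\"obner basis of $P$, in any linear coordinates and for any monomial order, contains an element of degree at least $\frac12D^{2^{m-1}}$.
\end{cor}

\begin{proof}
Let $J$ be an initial ideal of $P$. By upper semicontinuity of Betti numbers and the Taylor resolution, $D^{2^{m-1}}\le t_1(P)\le t_1(J)\le2t_0(J)$.
\end{proof}

\section{The case $\h(P)=3$}

Here the dual module $N^*$ enters the resolution of $P$, and we use that it is much simpler than $N$.

\begin{thm}\label{ht3}
Assume ${\rm char}(k)=0$, and let $s\ge2$ and $g\ge2s+1$. There is a homogeneous prime $P\subseteq R$ of height three such that:
\begin{itemize}
\item[(a)] $R/P$ is factorial and satisfies $(S_s)$ and $(R_\ell)$, where $\ell=\min\{6,g-3\}$;
\item[(b)] $P$ is generated by forms of a single degree $d_0=O(D^g)$;
\item[(c)] $\reg(P)\ge D^{2^{m-1}}$.
\end{itemize}
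\end{thm}

We first recall the generic situation.

\begin{lem}\label{pfaffian}
Let $r\ge5$ be odd, let $\Omega$ be a generic alternating $r\times r$ matrix over a field $K$, and let $\mathbf p$ be the row of its signed Pfaffians of size $r-1$.
\begin{itemize}
\item[(a)] $($\cite{BE}$)$ The ideal $(\mathbf p)$ has height three, and the complex
\[0\to K[\Omega]\xrightarrow{\ \mathbf p^t\ }K[\Omega]^r\xrightarrow{\ \Omega\ }K[\Omega]^r\xrightarrow{\ \mathbf p\ }K[\Omega]\]
is acyclic.
\item[(b)] $($\cite{Av}$)$ The ring $K[\Omega]/(\mathbf p)$ is a factorial domain.
\item[(c)] Its singular locus has codimension at least $7$.
\end{itemize}
\end{lem}

For (c), note that the alternating matrices of rank $r-3$ form one orbit of the general linear group, and that those of rank at most $r-5$ have codimension $\binom52=10$ among all alternating matrices.

\begin{proof}[Proof of Theorem~\ref{ht3}]
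Take $N$, $r=2u+1$ and $e$ from Corollary~\ref{syzygy}. Let $T=R[y_{ij}]$, where $1\le i<j\le\mu$, and set
\[\omega=\sum_{i<j}y_{ij}\,\nu_i\wedge\nu_j\in\bigwedge\nolimits^2(N\otimes T),\qquad d_0=e+u.\]
The formula $\delta(\nu)=\det(\nu\wedge\omega^u/u!)$ defines an element $\delta$ of degree $d_0$ in $\Hom_T(N\otimes T,T)=N^*\otimes T$. Consider the sequence of maps of degree zero
\[\mathbb G:\quad0\to T(-2d_0-1)\to(N^*\otimes T)(-d_0-1)\to(N\otimes T)(-d_0)\xrightarrow{\ \delta\ }T,\]
in which the first map sends $1$ to $\delta$ and the second is contraction with $\omega$.

On a sufficiently small affine open set $U'\subseteq U$, the module $N$ is free and the surjection $\bigwedge^2R^\mu\to\bigwedge^2N$ has free kernel. After an $\OO(U')$-linear change of the variables $y_{ij}$, the matrix of $\omega$ is a generic alternating matrix. So over $U'$ the sequence $\mathbb G$ is, up to units, a flat base change of the complex in Lemma~\ref{pfaffian}(a). The image of $\delta$ defines $U'\times Y$, where $Y$ is the product of an affine space and $\Spec\big(k[\Omega]/(\mathbf p)\big)$.

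For $\p\in Z$, Corollary~\ref{syzygy} and the assumption $g\ge2s+1$ give
\[\depth N_\p\ge s+1,\qquad\depth N^*_\p\ge s+2,\qquad\depth R_\p\ge s+3.\]
Also $n-3\ge4$. By Lemma~\ref{pfaffian}, both parts of Proposition~\ref{special} apply with $c=3$, $h=g+1$ and $\kappa=7$. We obtain a prime $P$ satisfying (a), and an exact sequence
\[0\to R(-2d_0-1)\to N^*(-d_0-1)\to N(-d_0)\to P\to0,\]
which proves (b). Since $\reg(N^*)\le1$, this sequence also yields
\[d_0+\reg(N)\le\max\{\reg(P),\ d_0+2,\ 2d_0\}.\]
By Corollary~\ref{syzygy}(b), $\reg(N)\ge D^{2^{m-1}}>2$. So either $\reg(P)\ge d_0+\reg(N)$ or $d_0\ge\reg(N)$. As $\reg(P)\ge d_0$, in both cases $\reg(P)\ge\reg(N)$, and (c) follows.
\end{proof}

\begin{proof}[Proof of part (b) of the Main Theorem]
Apply Theorem~\ref{ht3} with $s=2$ and $g=5$, so that $n=6m$, and choose $D$ in terms of $d$ as in the proof of part (a).
\end{proof}

\end{document}
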